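\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\FP}{\mathrm{FP}}

\begin{document}

\title{Anisotropy, division rings, and the Singer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the tensor square of a Hughes-free division ring is flat over the group algebra. In characteristic $2$, we combine this with an anisotropy property of the cup square to prove vanishing theorems up to the middle degree, and we lift them to characteristic $0$. This proves the Singer and Hopf--Thurston conjectures, in every dimension, for closed aspherical manifolds whose fundamental group is virtually bi-orderable or virtually RFRS, or more generally is virtually locally indicable with a Hughes-free division ring over $\F_2$. For such groups, of type $\FP_\infty$, we also prove the action dimension conjecture of Davis and Okun, and we show that acyclicity at infinity forces the low $L^2$-Betti numbers to vanish.
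\end{abstract}

\maketitle

\section{Introduction}

Papadakis and Petrotou \cite{PP} proved the $g$-conjecture for simplicial spheres by showing that, over a generic field of characteristic $2$, a nonzero class in the lower half of the artinian reduction has nonzero square. Karu, Larson, and Stapledon \cite{KLS} extended this \emph{anisotropy} to $p$th powers in characteristic $p$ and transferred it to characteristic $0$. The method gives control up to the middle degree with no appeal to positivity.

Another problem about the middle degree is the Singer conjecture, which says that the $L^2$-Betti numbers of a closed aspherical $n$-manifold vanish outside degree $n/2$. It implies the Hopf--Thurston inequality $(-1)^{n/2}\chi\ge 0$ for even $n$, which for right-angled reflection groups is the Charney--Davis inequality for $h$-vectors of flag spheres \cite{CD}. We show that anisotropy in characteristic $2$ applies to this problem once the generic field is replaced by a division ring. This proves the conjecture in all dimensions for a large class of fundamental groups, see Theorem~\ref{thm:singer}.

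All groups below are countable. A group $G$ is \emph{locally indicable} if each nontrivial finitely generated subgroup maps onto $\Z$. Let $k$ be a field, and let $D$ be a division ring which contains $kG$ and is generated by it as a division ring. For $H\le G$, write $D_H$ for the division subring generated by $kH$. Then $D$ is \emph{Hughes-free} if, whenever $H\le G$ is finitely generated, $N\lhd H$, and $H/N=\langle tN\rangle\cong\Z$, the powers of $t$ are linearly independent over $D_N$. We say that $G$ is \emph{Hughes-free over $k$} if it is locally indicable and such a $D$ exists. In that case $D$ is unique \cite{Hughes}.

Bi-orderable groups are Hughes-free over every field, by the Malcev--Neumann construction. So are residually (locally indicable amenable) groups \cite{JZ}. These include residually poly-$\Z$ groups and finitely generated residually finite rationally solvable (RFRS) groups. Jaikin-Zapirain conjectures that all locally indicable groups are Hughes-free over every field. This is known in characteristic $0$ \cite{JZLA}; see \cite{FGSP} for its status and for more examples.

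\begin{theorem}\label{thm:flat}
Let $k$ be a field, and let $G$ be Hughes-free over $k$, with division ring $D$. Then $D\otimes_k D$, with the action $g(a\otimes b)=ga\otimes gb$, is a flat $kG$-module.
\end{theorem}

In particular $\Tor_i^{kG}(D,D)=0$ for $i>0$, see Corollary~\ref{cor:ext}. The module $D$ itself is usually not flat.

\begin{example}
Let $G$ be free on $g$ and $h$. The equation $(g-1)a=(h-1)b$ has the solution $a=(g-1)^{-1}$, $b=(h-1)^{-1}$ in $D$, which accounts for the first $L^2$-Betti number of $G$. Theorem~\ref{thm:flat} says that $(g\otimes g-1)\xi=(h\otimes h-1)\eta$ has no nonzero solution in $D\otimes_kD$. A closely related property of the free field appears in \cite{MSY}.
\end{example}

Let $X$ be a space on which $G$ acts freely by covering transformations, with singular chain complex $C_*(X)$. Set
\[
b_i^D(X)=\dim_D H_i\big(D\otimes_{\Z G}C_*(X)\big)\quad\text{and}\quad H^i_G(X;M)=H^i\big(\Hom_{\Z G}(C_*(X),M)\big).
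\]
We say that $X$ has \emph{finite type} if $C_*(X)$ is homotopy equivalent to a complex of finitely generated free $\Z G$-modules. This holds if $X/G$ is a finite complex, and then $H^i_G(X;\F_2G)=H^i_c(X;\F_2)$. It also holds if $X=EG$ and $G$ is of type $\FP_\infty$.

\begin{theorem}\label{thm:two}
Let $G$ be Hughes-free over $\F_2$, with division ring $D$, and let $X$ be as above.
\begin{enumerate}
\item If $X$ has finite type and $H^i_G(X;\F_2G)=0$ for all $i\le 2m$, then $b^D_i(X)=0$ for all $i\le m$.
\item If $X/G$ is an $n$-manifold or a polyhedral $\F_2$-homology $n$-manifold, not necessarily compact, and $H_j(X;\F_2)=0$ for all $j>a$, then $b^D_j(X)=0$ whenever $2j>n+a$.
\end{enumerate}
\end{theorem}

Both bounds are sharp, as one sees from products of surfaces of genus $2$ with a sphere. Here are two consequences. The first uses the fibring theorems of Kielak \cite{Kielak} and Fisher \cite{Fisher}. The second was conjectured in \cite{CD}, and it was proved for $d=4$ and rational homology spheres in \cite{DO}.

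\begin{corollary}\label{cor:fibre}
Let $Y$ be a closed aspherical manifold whose fundamental group is virtually RFRS. If $\chi(Y)=0$, for example if $\dim Y$ is odd, then a finite index subgroup of $\pi_1Y$ maps onto $\Z$ with kernel of type $\FP$ over $\F_2$.
\end{corollary}

\begin{corollary}\label{cor:cd}
Let $\Delta$ be a flag $\F_2$-homology sphere of dimension $d-1$, with $d$ even. Then $(-1)^{d/2}\sum_i(-1)^ih_i(\Delta)\ge0$.
\end{corollary}

\smallskip

Theorem~\ref{thm:flat} also lets us pass to characteristic $0$. Write $b_i^{(2)}(X)$ for the $L^2$-Betti numbers of the $G$-space $X$.

\begin{theorem}\label{thm:lift}
Let $p$ be a prime, and let $G$ be Hughes-free over $\F_p$, with division ring $D$. If $X$ has finite type, then $b_i^{(2)}(X)\le b_i^D(X)$ for all $i$.
\end{theorem}

For residually (locally indicable amenable) groups, this follows from \cite{JZ}. Combining Theorem~\ref{thm:two} and Theorem~\ref{thm:lift} gives our main result.

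\begin{theorem}\label{thm:singer}
Let $\Gamma$ be a group of type $\FP_\infty$ with a finite index subgroup which is Hughes-free over $\F_2$. For example, $\Gamma$ may be virtually bi-orderable, virtually RFRS, or virtually residually poly-$\Z$.
\begin{enumerate}
\item If $\Gamma$ is a Poincar\'e duality group of dimension $n$, then $b_i^{(2)}(\Gamma)=0$ for $i\ne n/2$. In particular, every closed aspherical manifold with fundamental group $\Gamma$ satisfies the Singer conjecture and the Hopf--Thurston inequality.
\item If $\Gamma$ acts properly on a contractible $n$-manifold, then $b_i^{(2)}(\Gamma)=0$ for $i>n/2$.
\item If $H^i(\Gamma;\F_2\Gamma)=0$ for all $i\le 2m$, then $b_i^{(2)}(\Gamma)=0$ for all $i\le m$.
\end{enumerate}
\end{theorem}

Part (2) is the action dimension conjecture of Davis and Okun \cite{DO} for these groups. Part (3) involves no manifold. It shows, for instance, that if $\Gamma$ is a duality group of dimension $n$, then $b_i^{(2)}(\Gamma)=0$ for $i<n/2$.

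The classical cases of the Singer conjecture include $3$-manifolds, locally symmetric spaces, manifolds of sufficiently pinched negative curvature, and K\"ahler hyperbolic manifolds; see \cite[Chapter 11]{Luck}. In dimension $4$, it was proved for right-angled Coxeter groups in \cite{DO} and for groups with hierarchies in \cite{OS}, and a proof in general was announced in \cite{OAI}. The special role of the prime $2$ was observed by Avramidi, Okun, and Schreve, who showed that the analogue of the conjecture for mod $p$ homology growth fails for every odd $p$ \cite{AOS}; they study the case $p=2$ for reflection groups in \cite{AOS26}. Avramidi showed that the conjecture fails for rationally aspherical manifolds \cite{Avramidi}.

We do not treat arbitrary fundamental groups. Theorem~\ref{thm:singer} covers all virtually locally indicable groups of type $\FP_\infty$ if Jaikin-Zapirain's conjecture holds over $\F_2$, but we do not prove that conjecture.

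\smallskip

Section~\ref{sec:flat} contains the proof of Theorem~\ref{thm:flat}. In Section~\ref{sec:applications}, we prove Theorem~\ref{thm:two} and its corollaries, and then Theorem~\ref{thm:lift} and Theorem~\ref{thm:singer}. We refer to \cite{Brown} for group cohomology and to \cite{Luck} for $L^2$-Betti numbers.

\section{Proof of the flatness theorem}\label{sec:flat}

We will break a linear relation in $D\otimes_kD$ into homogeneous components, and show that each component is simpler than the original relation. Induction on the complexity of rational expressions is due to Hughes \cite{Hughes}, and our bookkeeping is a variant of that of Dicks, Herbera, and S\'anchez \cite{DHS}. The new point is Lemma~\ref{lem:components}, which recovers a tensor from its components.

\subsection{Laurent expansions}
Fix $k$, $G$, and $D$ as in Theorem~\ref{thm:flat}. Set $R=kG$ and $S=D\otimes_kD$. We view $R$ as a subring of $S$ via $g\mapsto g\otimes g$.

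We use two known facts. First, $D^{\mathrm{op}}$ is a Hughes-free division ring for $kG$ via $g\mapsto g^{-1}$. By Hughes' uniqueness theorem, $D$ therefore has an anti-automorphism $a\mapsto a^*$ with $g^*=g^{-1}$. Second, Gr\"ater \cite[Corollary 8.3]{Grater} proved that, for every subgroup $H$, the sum of the spaces $D_Hg$ over the cosets $Hg$ is direct; see also \cite[Section 2]{FSP}. Applying $*$ gives the same statement for the spaces $gD_H$. Set $S_H=R\cdot(D_H\otimes_kD_H)\subseteq S$. Since $g\cdot(D_H\otimes D_H)\subseteq gD_H\otimes D$, multiplication gives an isomorphism
\begin{equation}\label{eq:induced}
R\otimes_{kH}(D_H\otimes_kD_H)\xrightarrow{\ \sim\ }S_H.
\end{equation}

Let $H\le G$ be finitely generated, and let $\phi\colon H\to\Z$ be a surjection with kernel $N$. Choose $t$ with $\phi(t)=1$. As $D$ is Hughes-free, $P=\bigoplus_m D_Nt^m$ is a skew Laurent polynomial ring. It is an Ore domain with ring of fractions $D_H$. Hence $D_H$ embeds in the division ring of skew Laurent series in $t$, and also in that of skew Laurent series in $t^{-1}$. We write the two expansions of $a\in D_H$ as
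\[
a=\sum_m a^+_m\quad\text{and}\quad a=\sum_m a^-_m,\qquad a_m^\pm\in D_Nt^m,
\]
where $a_m^+=0$ for $m\ll0$ and $a_m^-=0$ for $m\gg0$. We call the $a^\pm_m$ the \emph{components} of $a$. For $m\in \Z$ and $a,b\in D_H$, define
\[
\pi_m(a\otimes b)=\sum_l a^+_{m+l}\otimes b^-_l .
\]
This sum is finite because the expansions run in opposite directions. Left multiplication by $h\in H$ shifts the degrees in both factors by $\phi(h)$, so $\pi_m$ is $kH$-linear. By \eqref{eq:induced}, it extends to a map of left $R$-modules $\pi_m\colon S_H\to S_H$. We apply it to vectors entrywise.

\begin{lemma}\label{lem:components}
Every $\xi\in S_H^r$ lies in the right $S$-submodule of $S^r$ generated by the vectors $\pi_m(\xi)$, $m\in\Z$.
\end{lemma}

\begin{proof}
Write $\xi=\sum_jx_j(a_j\otimes b_j)$ with $x_j\in R^r$ and $a_j,b_j\in D_H$. By the Ore condition, there is a nonzero $q\in P$ such that all $a_jq$ and $b_jq$ lie in $P$. An element of $P\otimes P$ is the finite sum of its images under the $\pi_m$, so
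\[
\xi\,(q\otimes q)=\sum_m\pi_m\big(\xi\,(q\otimes q)\big),
\]
with finitely many nonzero terms. Write $q=\sum_iq_i$ with $q_i\in D_Nt^i$. Multiplying out the expansions gives
\[
\pi_m\big(\xi\,(q\otimes q)\big)=\sum_{i,i'}\pi_{m-i+i'}(\xi)\,(q_i\otimes q_{i'}),
\]
which is again a finite sum. As $q\otimes q$ is a unit of $S$, the result follows.
\end{proof}

\subsection{Rational expressions}
We define three kinds of formal expressions by simultaneous recursion. Each has an evident \emph{value} in $D$.
\begin{itemize}
\item A \emph{word} is a finite, possibly empty, product $u=\alpha_1\cdots\alpha_s$ of atoms.
\item A \emph{sum} is a finite sum $E=\sum_{j=1}^sc_ju_jg_j$, where $c_j\in k$, $u_j$ is a word, and $g_j\in G$. It is \emph{normalized} if $s\ge1$ and $g_1=1$.
\item An \emph{atom} is an expression $E^{-1}$, where $E$ is a normalized sum with nonzero value.
\end{itemize}
The \emph{letters} of an expression are the group elements which occur in it, at any depth. Its \emph{weight} is the ordinal defined by
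\[
|\alpha_1\cdots\alpha_s|=\bigoplus_i\omega^{|\alpha_i|},\qquad
\Big|\sum_jc_ju_jg_j\Big|=\bigoplus_j\omega^{|u_j|},\qquad |E^{-1}|=|E|.
\]
Here $\oplus$ is the natural sum of ordinals, which is commutative, associative, and strictly increasing in each argument. We will use that $\beta\le\omega^\beta$, and that $\omega^\beta$ exceeds every finite natural sum of ordinals $\omega^\gamma$ with $\gamma<\beta$.

Conjugating all letters of an expression by $g\in G$ conjugates its value and preserves its weight. So we can move group elements past atoms without changing the weights of the atoms. In particular, a product of sums can be multiplied out to a sum. If a sum $E$ has nonzero value, then $E=E'g_1$ with $E'$ normalized, and so
\begin{equation}\label{eq:inverse}
\text{the inverse of the value of $E$ is the value of $\alpha g_1^{-1}$, for an atom $\alpha$ with $|\alpha|=|E|$.}
\end{equation}
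The values of sums therefore form a division ring containing $kG$, which must be $D$.

Now fix $H$, $\phi$, and $N$ as before. Call an expression \emph{neutral} if all of its letters lie in $N$. The value of a neutral expression lies in $D_N$, so it has only one component in each expansion.

\begin{lemma}\label{lem:weight}
Consider an expression which has letters in $H$ and is not neutral. Let $y$ be a component of its value, in either expansion.
\begin{enumerate}
\item If the expression is an atom $\alpha$, then $y$ is the value of a sum whose words are products of atoms of weight less than $|\alpha|$.
\item If it is a word $u$, then $y$ is the value of a sum whose words have weight less than $|u|$.
\item If it is a normalized sum $E$, then $y$ is the value of a sum of weight less than $|E|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the construction of the expression.

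Let $u=\alpha_1\cdots\alpha_s$. Then $y$ is a finite sum of products of components of the $\alpha_i$. Apply (1) to those $\alpha_i$ which are not neutral, and multiply out. Up to conjugation of atoms, each resulting word arises from $u$ by replacing every non-neutral atom with finitely many atoms of smaller weight. This proves (2).

Let $E=\sum_jc_ju_jg_j$ with $g_1=1$. If $u_j$ is neutral, then the $j$th term is homogeneous of degree $\phi(g_j)$, so it contributes either itself or $0$ to $y$. If $u_j$ is not neutral, then by (2) it contributes finitely many terms whose words have weight less than $|u_j|$. This proves (3) unless every $u_j$ is neutral. In that case $\phi(g_j)\ne0=\phi(g_1)$ for some $j$, so $y$ is the value of a proper subsum of $E$.

Let $\alpha=E^{-1}$. Let $e$ be the value of $E$, and let $e_l$ be its leading nonzero component. The expansion of $e^{-1}$ is
\[
\sum_{i\ge0}\big(-e_l^{-1}(e-e_l)\big)^ie_l^{-1},
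\]
so $y$ is a finite signed sum of products of $e_l^{-1}$ and components of $e$. By (3), each component of $e$ is the value of a sum $E'$ with $|E'|<|E|$, and the atoms in the words of $E'$ have weight at most $|E'|$. By \eqref{eq:inverse}, $e_l^{-1}$ is the value of an atom of weight less than $|E|$ times a group element. Multiplying out gives (1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flat}}
Let $A$ be a matrix over $R$ with $r$ columns. Let $Z$ be the right $S$-submodule of $S^r$ generated by $\{x\in R^r: Ax=0\}$. By the equational criterion for flatness, it suffices to show that every $\xi\in S^r$ with $A\xi=0$ lies in $Z$.

Let $u,u'$ be words and let $g,g'\in G$. Then
\begin{equation}\label{eq:standard}
ug\otimes u'g'=(g'\otimes g')\big(\tilde u\,g'^{-1}g\otimes\tilde u'\big),
\end{equation}
where $\tilde u$ and $\tilde u'$ are conjugates of $u$ and $u'$. So we can write
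\begin{equation}\label{eq:xi}
\xi=\sum_{j=1}^sx_j\,(u_jg_j\otimes u_j'),
\end{equation}
with $x_j\in R^r$, words $u_j$ and $u_j'$, and $g_j\in G$. We argue by transfinite induction on the weight
\[
\bigoplus_{j=1}^s\omega^{|u_j|\oplus|u'_j|}
\]
of such a presentation. If $s=0$, there is nothing to prove. Otherwise, we multiply on the right by the unit $g_1^{-1}\otimes1$, which does not change the weight, and assume that $g_1=1$.

Let $H$ be the subgroup generated by the $g_j$ and the letters of the $u_j$ and $u_j'$. The $x_j$ play no part in this definition. If $H$ is trivial, then each $u_jg_j\otimes u_j'$ is a scalar, so $\xi\in R^r$ and $\xi\in Z$.

If $H$ is nontrivial, choose a surjection $\phi\colon H\to\Z$. We have $\xi\in S_H^r$, and $A\pi_m(\xi)=\pi_m(A\xi)=0$ because $\pi_m$ is $R$-linear. We claim that each $\pi_m(\xi)$ has a presentation of smaller weight.

If $u_j$ and $u_j'$ are both neutral, then $\pi_m$ fixes the $j$th term of \eqref{eq:xi} when $m=\phi(g_j)$, and kills it otherwise. If they are not both neutral, then Lemma~\ref{lem:weight}(2) and \eqref{eq:standard} express the image of the $j$th term as a finite sum of terms $x(ug\otimes u')$ with $|u|\oplus|u'|<|u_j|\oplus|u_j'|$. This proves the claim unless all of the words are neutral. In that case, the surjectivity of $\phi$ gives a $j$ with $\phi(g_j)\neq0=\phi(g_1)$, so $\pi_m(\xi)$ is a proper subsum of \eqref{eq:xi}.

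By induction, $\pi_m(\xi)\in Z$ for all $m$. Lemma~\ref{lem:components} then gives $\xi\in Z$. \qed

\begin{corollary}\label{cor:ext}
For $i>0$, we have $\Tor_i^{kG}(D,D)=0$. If $V$ is a left $D$-module, then $H^i(G;\End_kV)=0$ for $i>0$, and $H^0(G;\End_kV)=\End_DV$.
\end{corollary}

\begin{proof}
We have $\Tor_i^{kG}(D,D)=H_i(G;D\otimes_kD)$ for the action $g(a\otimes b)=ag^{-1}\otimes gb$. The map $a\otimes b\mapsto a^*\otimes b$ identifies this module with $S$, so the first claim follows from Theorem~\ref{thm:flat}. As $V$ is a direct sum of copies of $D$ and $\Hom_D(-,V)$ is exact, for $i>0$ we get
\[
H^i(G;\End_kV)=\Ext^i_{kG}(V,V)=\Hom_D\big(\Tor_i^{kG}(D,V),V\big)=0 .
\]
Finally, the elements of $D$ which commute with a given $kG$-endomorphism of $V$ form a division subring containing $kG$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Applications in characteristic $2$}
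In this subsection, tensor products without a subscript are over $\F_2$. Let $G$ act freely on $X$ by covering transformations. For an $\F_2G$-module $M$, let $C^a(M)$ denote either the group of all equivariant singular $a$-cochains on $X$ with values in $M$, or the subgroup of those with compact support in $X/G$. In both cases, $C^a(-)$ is an exact functor. Write $H^a(M)$ for the cohomology of $C^*(M)$.

The next result is our form of anisotropy, and it holds for any group. It says that a cocycle of the lowest degree can be recovered from its square and the homotopies which express the symmetry of that square. It is a version of the identity $\mathrm{Sq}^0=\mathrm{id}$ with twisted coefficients, in the spirit of Smith theory and of the use of van Kampen's obstruction in \cite{BKK}.

\begin{proposition}\label{prop:anisotropy}
If $H^a(M\otimes M)=0$ for all $a\le2m$, then $H^a(M)=0$ for all $a\le m$.
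\end{proposition}

\begin{proof}
By induction on $m$, we may assume that $H^a(M)=0$ for $a<m$. Let $u\in C^m(M)$ be a cocycle. We will show that it is a coboundary.

Set $W=M\otimes M$, and let $s$ be the sum of the identity and the map which exchanges the two factors. Then $s^2=0$. The map $x\mapsto x\otimes x$ induces an isomorphism of $G$-modules $M\to\ker s/sW$. Let $\rho\colon\ker s\to M$ be the resulting surjection, so $\rho(x\otimes x)=x$ and $\ker\rho=sW$.

We use Steenrod's higher diagonals \cite{Steenrod}. These are natural maps $\Delta_i$ of degree $i$ from $C_*(X;\F_2)$ to its tensor square. They satisfy $\partial\Delta_i+\Delta_i\partial=(1+T)\Delta_{i-1}$, where $T$ exchanges the factors and $\Delta_{-1}=0$. For an $a$-simplex $\sigma$, the chain $\Delta_i\sigma$ is a sum of tensor products of faces of $\sigma$. It is $\sigma\otimes\sigma$ if $i=a$, and it is $0$ if $i>a$. For $0\le a\le 2m$, set
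\[
v_a=(u\otimes u)\circ\Delta_{2m-a}\in C^a(W),
\]
and set $v_{2m+1}=0$. Then
\begin{equation}\label{eq:steenrod}
\delta v_a=sv_{a+1},\qquad v_a=0\ \text{ for }a<m,\qquad v_m(\sigma)=u(\sigma)\otimes u(\sigma).
\end{equation}

We first find cochains $w_a\in C^a(W)$, with $w_{2m}=0$ and $w_{-1}=0$, such that
\begin{equation}\label{eq:descent}
v_a+sw_a=\delta w_{a-1}\qquad\text{for }0\le a\le 2m.
\end{equation}
We work downwards from $a=2m$, where the left side is a cocycle by \eqref{eq:steenrod}. If \eqref{eq:descent} holds for $a+1$, then
\[
\delta(v_a+sw_a)=sv_{a+1}+s(v_{a+1}+sw_{a+1})=0.
\]
In each case $H^a(W)=0$, so we can choose $w_{a-1}$. If $m=0$, then \eqref{eq:descent} says that $v_0=0$, so $u=0$. Assume from now on that $m\ge1$.

We now work upwards. Suppose that $0\le a\le m-1$ and $w_{a-1}=0$. Then $sw_a=0$ by \eqref{eq:steenrod} and \eqref{eq:descent}. Applying $\rho$ to \eqref{eq:descent} for $a+1$ gives
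\[
\delta\rho(w_a)=\rho(v_{a+1}).
\]
If $a=m-1$, then the right side is $u$, and we are done. If $a<m-1$, then $\rho(w_a)$ is a cocycle, and so it is a coboundary. By exactness of $C^*(-)$, we have $w_a=\delta e+sf$ for some $e\in C^{a-1}(\ker s)$ and $f\in C^a(W)$. Replace $w_a$ by $0$ and $w_{a+1}$ by $w_{a+1}+\delta f$. This preserves \eqref{eq:descent}, because
\[
v_{a+1}+s(w_{a+1}+\delta f)=\delta(w_a+sf)=0
\]
and $\delta w_{a+1}$ is unchanged. We can therefore pass from $a$ to $a+1$, until we reach $a=m-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We apply Proposition~\ref{prop:anisotropy} with $M=D$, so $M\otimes M=S$ is flat by Theorem~\ref{thm:flat}.

For (1), use all cochains. As $X$ has finite type and $S$ is flat, for $i\le 2m$ we have
\[
H^i_G(X;S)=H^i_G(X;\F_2G)\otimes_{\F_2G}S=0 .
\]
So $H^i_G(X;D)=0$ for $i\le m$. This group is the $D$-dual of $H_i(D\otimes_{\Z G}C_*(X))$.

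For (2), use cochains with compact support. Poincar\'e duality identifies $H^i(M)$ with the homology of $X/G$ in degree $n-i$ with local coefficients in $M$. There is no orientation twist in characteristic $2$. By flatness,
\[
H^i(S)\cong H_{n-i}(X;\F_2)\otimes_{\F_2G}S=0\qquad\text{for } i<n-a.
\]
So $H^i(D)=0$ whenever $2i<n-a$. Poincar\'e duality and the anti-automorphism $*$ identify $H^i(D)$ with $H_{n-i}(D\otimes_{\Z G}C_*(X))$.
\end{proof}

\begin{corollary}\label{cor:mod2singer}
Let $G$ be Hughes-free over $\F_2$. Suppose that $G$ is a Poincar\'e duality group of dimension $n$, or that it is the fundamental group of a finite aspherical complex which is an $\F_2$-homology $n$-manifold. Then $b_i^D(EG)=0$ for $i\neq n/2$.
\end{corollary}

\begin{proof}
In both cases, $EG$ has finite type and $H^i(G;M)\cong H_{n-i}(G;M)$ for every $\F_2G$-module $M$. Taking $M=\F_2G$ shows that Theorem~\ref{thm:two}(1) applies whenever $2m<n$. So $H^i(G;D)=0$ for $i<n/2$. Taking $M=D$ gives the vanishing for $i>n/2$.
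\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fibre}]
After passing to a finite cover, we may assume that $G=\pi_1Y$ is RFRS. Let $n=\dim Y$. As $\chi(Y)=\sum_i(-1)^ib_i^D(EG)$, Corollary~\ref{cor:mod2singer} shows that all $b_i^D(EG)$ vanish. Fisher \cite{Fisher} proved that a nontrivial RFRS group of type $\FP_n$ over a field, whose Betti numbers over the Hughes-free division ring vanish in degrees at most $n$, has a finite index subgroup which maps onto $\Z$ with kernel of type $\FP_n$ over that field. Here the kernel has cohomological dimension at most $n$, so it is of type $\FP$ over $\F_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cd}]
Let $\Delta$ have $r$ vertices. Let $Y\subseteq[0,1]^r$ be the union of those faces of the cube whose set of free coordinates is a face of $\Delta$. Every vertex link of $Y$ is $\Delta$, so $Y$ is an $\F_2$-homology $d$-manifold, and it is aspherical because $\Delta$ is flag \cite{CD}. It is a special cube complex, so $G=\pi_1Y$ embeds in a right-angled Artin group \cite{HW}. Hence $G$ is residually torsion-free nilpotent, and so it is Hughes-free over $\F_2$. By Corollary~\ref{cor:mod2singer}, $(-1)^{d/2}\chi(Y)=b^D_{d/2}(EG)\ge0$. Counting cells gives
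\[
\chi(Y)=\sum_{F\in\Delta}(-1)^{|F|}2^{r-|F|}=2^{r-d}\sum_i(-1)^ih_i(\Delta).\qedhere
\]
\end{proof}

\subsection{Applications in characteristic $0$}
As in \cite[Section 3.2]{KLS}, we reach characteristic $0$ through a valuation ring. Here the valuation ring is noncommutative, and we construct it using Corollary~\ref{cor:ext}.

\begin{proposition}\label{prop:lift}
Let $G$ be Hughes-free over $\F_p$, with division ring $D$. There is a ring $\Lambda\supseteq\Z G$ with the following properties.
\begin{enumerate}
\item $\Lambda$ has no $p$-torsion, and $\Lambda/p\Lambda\cong D$ as $\F_pG$-rings. Each nonzero element of $\Lambda$ is a unit times a power of $p$, so $\Lambda[1/p]$ is a division ring.
\item The division subring of $\Lambda[1/p]$ generated by $\Q G$ is Hughes-free.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V=D$, viewed as a left $D$-module. Let $\widehat V$ be the $p$-adic completion of the free abelian group on an $\F_p$-basis of $V$, and set $B=\End_\Z\widehat V$. Then $B$ has no $p$-torsion, it is $p$-adically complete, and $B/pB=\End_{\F_p}V$. For $l\ge1$, the map $(B/p^{l+1}B)^\times\to(B/p^lB)^\times$ is onto, and its kernel is the additive group $\End_{\F_p}V$. By Corollary~\ref{cor:ext}, $H^2(G;\End_{\F_p}V)=0$. So the action of $G$ on $V$ lifts, one step at a time, to a homomorphism $G\to B^\times$. The induced map $\Z G\to B$ is injective, because it is injective modulo $p$.

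Let $N$ be any subgroup of $G$, and let $B^N$ be its centralizer in $B$. The division ring $D_N$ is Hughes-free for $\F_pN$, and $V$ is a $D_N$-module. So Corollary~\ref{cor:ext} gives $H^1(N;\End_{\F_p}V)=0$ and $H^0(N;\End_{\F_p}V)=\End_{D_N}V$. Lifting invariants one step at a time, we see that $B^N$ maps onto $\End_{D_N}V$.

Let $\Lambda_N$ be the centralizer of $B^N$ in $B$. It contains $\Z N$, it is contained in $\Lambda_G$, and $\Lambda_N\cap pB=p\Lambda_N$. The image of $\Lambda_N$ in $B/pB$ centralizes $\End_{D_N}V$. As $V$ is a nonzero vector space over $D_N$, the centralizer of $\End_{D_N}V$ is $D_N$. Thus
\[
\Lambda_N/p\Lambda_N\subseteq D_N .
\]
An element of $\Lambda_N$ which is not divisible by $p$ is therefore invertible in $B/pB$. By completeness it is invertible in $B$, and its inverse lies in $\Lambda_N$. It follows that every nonzero element of $\Lambda_N$ is a unit times a power of $p$. Also, $\Lambda_N/p\Lambda_N$ is a division ring containing $\F_pN$, so it equals $D_N$. Taking $\Lambda=\Lambda_G$ proves (1).

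For (2), let $H\le G$ be finitely generated with $H/N=\langle tN\rangle\cong\Z$. The division ring generated by $\Q N$ lies in $\Lambda_N[1/p]$. Suppose that there is a nontrivial relation $\sum_ia_it^i=0$ with $a_i\in\Lambda_N[1/p]$. After scaling by a power of $p$, all $a_i$ lie in $\Lambda_N$ and one of them is a unit. Reducing modulo $p$ gives a nontrivial relation over $D_N$, which contradicts the assumption that $D$ is Hughes-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JZLA} proved that, for a countable locally indicable group, the division closure of $\Q G$ in the algebra of operators affiliated to the group von Neumann algebra is a Hughes-free division ring. By Hughes' uniqueness theorem, it is isomorphic to the division ring in Proposition~\ref{prop:lift}(2). So the von Neumann rank of a matrix $A$ over $\Z G$ is its rank over $\Lambda[1/p]$.

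If $A$ has rank $r$ over $D$, then it has an $r\times r$ submatrix which is invertible over $D$. As $\Lambda$ is a local ring with residue ring $D$, this submatrix is invertible over $\Lambda$. So the von Neumann rank of $A$ is at least $r$. Apply this to the differentials of a complex of finitely generated free $\Z G$-modules which is homotopy equivalent to $C_*(X)$. Each of $b_i^{(2)}(X)$ and $b_i^D(X)$ is the rank of the $i$th module minus the ranks of the two adjacent differentials, so the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singer}]
Let $G\le\Gamma$ be a finite index subgroup which is Hughes-free over $\F_2$. Then $G$ is of type $\FP_\infty$, and Theorem~\ref{thm:lift} gives
\[
[\Gamma:G]\,b_i^{(2)}(\Gamma)=b_i^{(2)}(G)\le b_i^D(EG).
\]
In case (1), $G$ is a Poincar\'e duality group of dimension $n$, and we apply Corollary~\ref{cor:mod2singer}. The Hopf--Thurston inequality follows because the Euler characteristic is the alternating sum of the $L^2$-Betti numbers. In case (2), $G$ is torsion-free, so it acts freely on the interior $X$ of the manifold. As $X$ is contractible, $b_i^D(EG)=b_i^D(X)$, and we apply Theorem~\ref{thm:two}(2) with $a=0$. In case (3), Shapiro's lemma gives $H^i(G;\F_2G)\cong H^i(\Gamma;\F_2\Gamma)$, and we apply Theorem~\ref{thm:two}(1) to $X=EG$.
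\end{proof}

\begin{remark}
The same argument applies to manifolds which are not aspherical. Let $X$ be a regular cover of a closed triangulated $n$-manifold, and suppose that the deck group is Hughes-free over $\F_2$. If $H_j(X;\F_2)=0$ for $j>a$, then Theorem~\ref{thm:two}, Theorem~\ref{thm:lift}, and Poincar\'e duality show that $b_j^{(2)}(X)=0$ whenever $|2j-n|>a$.
\end{remark}

\end{document}
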